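# Pinning and homoclinic snaking of hexagons in the planar Swift–Hohenberg equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Numerical and formal studies predict that a front between hexagons and a uniform state locks to the hexagonal lattice, and that localized strips of hexagons therefore lie on snaking branches. We prove this for the quadratic–cubic Swift–Hohenberg equation in two space dimensions, for all small values of the quadratic coefficient outside a discrete set. No hypothesis is made on the fronts and no computer is used. The pinning interval is exponentially narrow, and the limiting front is not known in closed form. We avoid analysing its nearest complex singularity by continuing a pinning functional to imaginary values of the parameter, where its residues are sums of positive terms.

**Keywords.** Homoclinic snaking · Hexagon fronts · Pinning · Swift–Hohenberg equation · Exponentially small splitting

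**Mathematics Subject Classification (2020).** 35B36 · 34C37 · 35B32 · 35J61 · 34M40

## 1 Introduction

Hexagons are the typical outcome of a Turing instability in the plane, and near onset they coexist with the uniform state. The standard model is the Swift–Hohenberg equation

$$u_t=-(1+\Delta)^2u-\mu u+\nu u^2-u^3,\qquad (x,y)\in\mathbb R^2. \tag{1.1}$$

Lloyd, Sandstede, Avitabile and Champneys [1] computed steady strips of hexagons embedded in the state $u=0$. They found that these strips *snake*: along a branch of solutions, $\mu$ oscillates across a fixed interval while new rows of cells are added. The explanation goes back to Pomeau [2]. A front should be *pinned* by the cells, and so remain stationary on a whole interval of parameters.

A forcing theory [3, 4] derives snaking from a loop of patterned fronts. Van den Berg, Duchesne and Lessard [5] constructed such loops with computer assistance and proved snaking in one space dimension, for (1.1) with $\nu=2$ and for a Gray–Scott model. Their setting is an ordinary differential equation in $\mathbb R^4$.

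For hexagons the steady problem is a partial differential equation, and less is known. Kozyreff and Chapman [6] derived an exponentially small pinning range by formal asymptotics. Moving hexagon fronts were constructed in [7, 8], and stationary connections between hexagons and rolls were validated for amplitude equations in [9]. Recently, Xie, Wu and Xie [10] followed a branch of fully localized patches through two folds by a computer-assisted proof. To our knowledge, neither pinning of hexagon fronts nor a branch of localized hexagons with infinitely many folds has been established. We refer to [11] for a survey.

In this paper we prove both. All solutions are even and $4\pi/\sqrt3$-periodic in $y$, which corresponds to the $\langle10\rangle$ orientation of [1]. We put

$$\varepsilon=\nu\sqrt{8/135}.$$

For $\mu/\varepsilon^2$ near $1$ and $(q-1)/\varepsilon$ near $0$, equation (1.1) has a periodic steady state close to
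$$\tfrac{8\nu}{45}\big(\cos qx+2\cos\tfrac{qx}{2}\cos\tfrac{\sqrt3y}{2}\big),$$
which we call the *hexagon* with wavenumber $q$.

**Definition 1.1.** A *hexagon front* is a steady state that converges exponentially to $0$ as $x\to-\infty$ and to a hexagon as $x\to+\infty$. A *hexagon strip* is a steady state that decays exponentially as $|x|\to\infty$ and is uniformly close to a hexagon front followed by a reflected copy of that front.

**Theorem 1.2.** There is $\nu_0>0$ such that for each $\nu\in(0,\nu_0)$ the following statements hold.

1. **Loop of fronts.** There is an analytic family of hexagon fronts $(u_s,\mu(s),q(s))$, $s\in\mathbb R$, with interface near $qx=s$. The functions $\mu$ and $q$ are $2\pi$-periodic, $\mu(s)=\varepsilon^2(1+o(1))$, and $u_{s+2\pi}$ is $u_s$ translated by one row of cells.

2. **Pinning.** Let $[\mu_-,\mu_+]$ be the range of $\mu(s)$. Then $\mu_-<\mu_+$ for all $\nu$ outside a set with no accumulation point in $(0,\nu_0)$. Moreover,
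$$-2\pi\le\limsup_{\nu\to0}\ \varepsilon\log(\mu_+-\mu_-)<-\pi/\sqrt2. \tag{1.2}$$

3. **Snaking.** There are two analytic curves of hexagon strips, parameterized by $s\in(-\infty,s_0)$. One is symmetric under a reflection and the other under a glide reflection. The strips have width $2|s|/q+O(1)$, and their parameter value differs from $\mu(s)$ by an amount exponentially small in $|s|$. Hence, whenever $\mu_-<\mu_+$, each curve has infinitely many folds and contains infinitely many distinct strips for every $\mu\in(\mu_-,\mu_+)$.

**Remark 1.3.** The theorem does not determine the exact exponential rate, and it does not exclude exceptional values of $\nu$ accumulating at $0$. Stability, other orientations and fully localized patches are not treated.

The main difficulty is the lower bound in (1.2), since pinning is invisible to every order in $\varepsilon$. The usual approach locates the complex singularity of the limiting front nearest to the real axis and shows that an associated Stokes constant is nonzero, often by computation [12, 13]. For hexagons, the limiting front solves a system with two degrees of freedom, and we know neither the position nor the type of that singularity.

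We study instead the first harmonic $F$ of the energy of a front with respect to its position, as a function of $w=1/\varepsilon$. A pinning interval narrower than (1.2) allows would make $F$ very small for real $w$. We extend $F$ to the upper half-plane, up to exponentially small errors, and carry this smallness towards the imaginary axis by the Phragmén–Lindelöf principle. On that axis the zero state has oscillatory spatial modes, and $F$ has poles at their resonances. The residues depend only on the tail of the front, and a positivity property shows that they are too large.

The only quantitative information needed about the core of the limiting front is that it is analytic in a strip of half-width greater than $\pi/\sqrt2$.

Several tools are borrowed: the parameterization method [14], far-field/core decompositions [15], and wavenumber selection by a conserved quantity [1]. Sign-definite recursions have been used before to show that Stokes constants do not vanish, for example in [16].

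Section 2 formulates the zero-finding problems for real and complex $\varepsilon$. Section 3 contains the estimates on $F$. Section 4 applies them to prove Theorem 1.2. The strip of analyticity is obtained in Appendix A.

## 2 Zero-finding problems for the hexagon fronts

Throughout, $\delta>0$ is a small number, fixed only at the end of Section 3. The quantity $|w|=1/|\varepsilon|$ is large, depending on all other choices.

### 2.1 Scaling and the hexagons

Set
$$u=\tfrac{4\nu}{45}U,\quad \mu=\varepsilon^2\alpha,\quad q=1+\varepsilon\beta,\quad \theta=qx,\quad z=(\theta,y),$$
with $(\alpha,\beta)$ near $(1,0)$. Let $\Gamma=\{(l/2,\sqrt3j/2):l+j\text{ even}\}$, and let $\Gamma_0$ consist of its six unit vectors. We write $\mathbb T$ for the torus with characters $e^{ik\cdot z}$, $k\in\Gamma$. The mean over $\mathbb T$ is $\langle\cdot\rangle$, and the mean in $y$ alone is $\langle\cdot\rangle_y$.

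A function $U(X,z)$ on $\mathbb R\times\mathbb T$ restricts to the function $U|_s(z)=U(\varepsilon(\theta-s),z)$ on the cylinder. Under this restriction, $D=\partial_\theta+\varepsilon\partial_X$ becomes $\partial_\theta$. With $N(U)=-U^3/2+U^4/30$, the steady equation and its Lagrangian are

$$\mathcal N(U)=w^2(1+q^2D^2+\partial_y^2)^2U+\alpha U+N'(U)=0,$$

$$\mathcal L(U)=\tfrac12w^2\big((1+q^2D^2+\partial_y^2)U\big)^2+\tfrac12\alpha U^2+N(U).$$

The linear part $M(\partial_X)$ of $\mathcal N$ multiplies $e^{\xi X+ik\cdot z}$ by

$$M_k(\xi)=w^2\big(1-k_2^2-q^2(k_1-i\varepsilon\xi)^2\big)^2+\alpha .$$

For $k\in\Gamma_0$, its limit as $\varepsilon\to0$ is $M_k^0(\xi)=\alpha-4k_1^2(\xi+i\beta k_1)^2$. For all other $k$ we set $1/M_k^0=0$. Factoring the bracket gives two bounds, valid also for complex $\varepsilon$.

- **(S1)** If $|k_2|<1$, then $|M_k(\xi)-\alpha|\ge C^{-1}\min_\pm|\xi-\xi_k^\pm|^2$, where $\xi_k^\pm=iw(\pm\sqrt{1-k_2^2}/q-k_1)$. These points lie in $iw\mathbb Z+O(1)$, and the integer $0$ occurs only for $k\in\Gamma_0$.
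- **(S2)** If $|k_2|>1$, then $k_2^2-1\ge2$. Hence $|M_k(\xi)|\ge C_\delta^{-1}|w|^2$ whenever $|\operatorname{Re}(\varepsilon\xi)|\le(1-\delta/2)\sqrt2$.

At $\varepsilon=0$ we obtain the amplitude equation $\mathcal N^0(A)=M^0(\partial_X)A+\Pi N'(A)=0$, where $\Pi$ projects onto the modes in $\Gamma_0$. For $(\alpha,\beta)=(1,0)$ and

$$U_0=2a(X)\cos\theta+4b(X)\cos\tfrac\theta2\cos\tfrac{\sqrt3y}2,$$

it reads

$$4a''=a-3b^2+\tfrac25a^3+\tfrac85ab^2,\qquad b''=b-3ab+\tfrac45a^2b+\tfrac65b^3. \tag{2.1}$$

The equilibrium $(1,1)$ is hyperbolic. The squares of its exponents are the eigenvalues of $\left(\begin{smallmatrix}0.95&-0.7\\-1.4&2.4\end{smallmatrix}\right)$, and both exceed $0.4$. The implicit function theorem therefore gives smooth hexagons $H(z;\varepsilon,\alpha,\beta)$, even in $\theta$ and holomorphic in the parameters near $(0,1,0)$. Their modes outside $\Gamma_0$ are $O(\varepsilon^2)$.

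### 2.2 The limiting front

**Lemma 2.1.** System (2.1) has an orbit from $(0,0)$ to $(1,1)$ with $a',b'>0$. As $X\to-\infty$, we have $a\sim c_ae^{X/2}$ and $b\sim c_be^X$ with $c_a,c_b>0$. For some $d\in(\pi/\sqrt2,9/4)$, the orbit is bounded and holomorphic on a strip slightly wider than $|\operatorname{Im}X|\le d$.

*Proof.* System (2.1) is the Euler–Lagrange system of $\int 4a'^2+2b'^2+\mathcal V$, where
$$\mathcal V=a^2+2b^2-6ab^2+\tfrac15a^4+\tfrac85a^2b^2+\tfrac65b^4 .$$
With $t=(ab^2)^{1/3}$, the weighted arithmetic–geometric mean inequality gives $\mathcal V\ge3t^2(1-t)^2$ on $[0,1]^2$, with equality only if $a=b$. So $\mathcal V$ has exactly two zeros there, both nondegenerate, and a minimizing connection within the square exists. On each side of the square, the outward derivative of $\mathcal V$ is nonnegative. The constraint therefore exerts no force, and the minimizer solves (2.1).

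Since $\mathcal V_{ab}\le0$, the componentwise maximum and minimum of two translates are again minimizers. They are analytic, so translates are ordered and $a',b'\ge0$. The strong maximum principle gives strict inequalities.

The equation for $b$ is linear and homogeneous in $b$, so $c_b>0$. If $c_a=0$, then $a\sim-c_b^2e^{2X}/5<0$, which is impossible. The last assertion is proved in Appendix A. ∎

By Gronwall's inequality on vertical segments, the convergence at both ends is exponential throughout the strip. Put
$$Q=N''(U_0),\qquad \chi=\tfrac12(1+\operatorname{erf}X),\qquad \ell(U)=\int e^{-X^2}\langle U\cos\theta\rangle\,dX .$$
A subscript $\gamma$ on a function space indicates the weight $\cosh(\gamma\operatorname{Re}X)$. We use $\gamma=1/4$ and $\gamma=1/5$.

**Lemma 2.2.** On each line $\operatorname{Im}X=Y$ with $|Y|\le d$, the derivative at the limiting front of
$$(A,\alpha,\beta)\mapsto\big(\mathcal N^0(\chi H+A),\ \ell(\chi H+A-U_0)\big)$$
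is an isomorphism from $H^{m+2}_\gamma\times\mathbb C^2$ to $H^m_\gamma\times\mathbb C$, for every $m\ge0$.

*Proof.* First let $Y=0$. The linearization in $A$ splits into parts even and odd in $\theta$. Each is a symmetric $2\times2$ system. The even part is cooperative and has the positive solution $(a',b')$. The odd part has the solution $(a,-b/2)$, and becomes cooperative after changing the sign of its second component. By the ground-state substitution, every decaying solution of either system is a multiple of the solution just given.

The even part thus has index $0$, with kernel and cokernel spanned by $U_0'$. The odd part has exponents $0,0,\pm\sqrt{27}/2$ at $+\infty$. It has index $-1$, trivial kernel, and cokernel spanned by $\partial_\theta U_0$.

The $\alpha$-derivative is even, and pairs with $U_0'$ to give $\int\langle U_0U_0'\rangle=3$. The $\beta$-derivative is odd, and pairs with $\partial_\theta U_0$ to give a nonzero multiple of $\sum_{\Gamma_0}k_1^4\int U_{0,k}U_{0,k}'>0$. Finally, $\ell(U_0')>0$.

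For $Y\ne0$ the indices are the same. Solutions of the linearized system extend to the strip with the same growth rates, and the three integrals are unchanged by Cauchy's theorem. ∎

### 2.3 Local unstable manifold of the zero state

Let $\lambda_1,\dots,\lambda_4$ be the roots of $M_k$ near $\frac12,\frac12,1,1$, for $k\in\Gamma_0$ with $k_1=1,-1,\frac12,-\frac12$ respectively. For $\mathbf n\in\mathbb N^4$ define the *order* $|\mathbf n|=n_1+n_2+2n_3+2n_4$ and the exponent $\lambda_{\mathbf n}=\sum n_i\lambda_i$. For $c\in\mathbb C^4$, set

$$S_n=-\sum_{1\le|\mathbf n|\le n}s_{\mathbf n}(z)\,(-c)^{\mathbf n}e^{\lambda_{\mathbf n}X}.$$

The four linear coefficients are $e^{\pm i\theta}$ and $2e^{\pm i\theta/2}\cos(\sqrt3y/2)$. The others are defined by

$$-M(\lambda_{\mathbf n})s_{\mathbf n}=\tfrac32(s*s)_{\mathbf n}+\tfrac2{15}(s*s*s)_{\mathbf n}, \tag{2.2}$$

where $*$ is the Cauchy product. Then $\mathcal N(S_n)$ contains only terms of order greater than $n$. The function $s_{\mathbf n}$ has $\theta$-frequency $n_1-n_2+(n_3-n_4)/2$.

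At $(\varepsilon,\alpha,\beta)=(0,1,0)$, the divisors in (2.2) are $k_1^2|\mathbf n|^2-1\ge5/4$. So every $s_{\mathbf n}$ has nonnegative Fourier coefficients. Near $-\infty$ we have $U_0=S_\infty$ with $c=c_0=(c_a,c_a,c_b,c_b)$.

Consider the positive series $\sum s_{\mathbf n}c_0^{\mathbf n}t^{|\mathbf n|}$, where $t=e^{X/2}$. Its amplitudes solve (2.1) with the signs of the quadratic terms reversed. They blow up, so the radius of convergence is finite. **We translate the limiting front so that this radius is $1$.** Because of the term $3ab$, the $b$-component alone also has radius $1$.

**Lemma 2.3.** Fix $\tau\in\mathbb R$. As $|w|\to\infty$ and $(c,\alpha,\beta)\to(c_0,1,0)$, the coefficients with $|\mathbf n|\le2(1-\delta)|w|$ are well defined, and the sum

$$\sum_{|\mathbf n|\le2(1-\delta)|w|}\|s_{\mathbf n}\|\,|c^{\mathbf n}|\,e^{\tau(n_1-n_2)}\Big(\frac{e^{-\delta/4}}{\cosh\tau}\Big)^{|\mathbf n|} \tag{2.3}$$

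stays bounded. Here $\|\cdot\|$ is the $\ell^1$ norm of the Fourier coefficients.

*Proof.* We first treat $\varepsilon=0$. Let $A_1,\dots,A_4$ be the amplitudes of the positive series with $c=(c_ae^\tau,c_ae^{-\tau},c_b,c_b)$. They are positive and increasing. Write $A_{1,2}=\mathfrak ae^{\pm\psi_1}$ and $A_{3,4}=\mathfrak be^{\pm\psi_2}$. The equations are

$$4A_{1,2}''=P_1A_{1,2}+3A_{3,4}^2,\qquad A_{3,4}''=P_2A_{3,4}+3A_{1,2}A_{4,3},$$

with $P_1=1+\frac25\mathfrak a^2+\frac85\mathfrak b^2$ and $P_2=1+\frac45\mathfrak a^2+\frac65\mathfrak b^2$.

For $\Theta=\psi_1-2\psi_2$ and $I=\mathfrak b^2\psi_2'=-4\mathfrak a^2\psi_1'$, they give
$$\Theta'=-\Big(\frac1{4\mathfrak a^2}+\frac2{\mathfrak b^2}\Big)I,\qquad I'=3\mathfrak a\mathfrak b^2\sinh\Theta .$$
Since $\mathfrak a$ and $\mathfrak b$ increase, the Sonin-type function
$$\cosh\Theta+\Big(\frac1{4\mathfrak a^2}+\frac2{\mathfrak b^2}\Big)\frac{I^2}{6\mathfrak a\mathfrak b^2}$$
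is nonincreasing. Its limit at $-\infty$ is $\cosh\tau$. Consequently
$$4\mathfrak a''\le P_1\mathfrak a+3\mathfrak b^2\cosh\tau,\qquad \mathfrak b''\le P_2\mathfrak b+3\mathfrak a\mathfrak b\cosh\tau .$$

By comparison in the Volterra equations from $-\infty$, the pair $(\mathfrak a,\mathfrak b)$ lies below the solution of the corresponding equalities with the same leading terms. That solution is a positive series, whose coefficients of order $m$ are at most $(\cosh\tau)^m$ times those for $\tau=0$. So $\mathfrak a,\mathfrak b,I$, and hence all the $A_i$, remain finite for $t<1/\cosh\tau$. Pringsheim's theorem now gives (2.3) at $\varepsilon=0$.

For $\varepsilon\ne0$, regard (2.2) as a fixed-point equation in the Banach algebra defined by the weights in (2.3). Replace $1/M$ by $0$ beyond order $2(1-\delta)|w|$. Up to that order, $|\varepsilon\lambda_{\mathbf n}|\le1-\delta/2$. By (S1) and (S2), $|M_k(\lambda_{\mathbf n})|\ge C_\delta^{-1}|\mathbf n|^2$ for large $|\mathbf n|$, uniformly in $k$. So the multiplier $1/M$ converges in norm to its value at $\varepsilon=0$. The limiting linearization is the identity plus a compact operator that raises the order, and is therefore invertible. The implicit function theorem finishes the proof. ∎

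We record a consequence for $\operatorname{Re}X\le-\delta$ and $|\operatorname{Im}X|\le d$. Let $n\le n'\le2(1-\delta)|w|$. Then $S_n$ is bounded independently of $n$ and $w$, and

$$\mathcal N(S_n),\ \ S_{n'}-S_n=O\big(|w|^Ce^{(r+1/4)(\operatorname{Re}X+\delta)}\big),\qquad r=(1-\delta)n/2. \tag{2.4}$$

The same bounds hold for any fixed number of derivatives.

### 2.4 The loop of fronts

Let $\varepsilon>0$ and $|\operatorname{Im}s|\le dw$. For real $\theta$, the variable $X=\varepsilon(\theta-s)$ runs along the line with $Y=-\varepsilon\operatorname{Im}s$. We seek a solution $\chi H+v$ on the cylinder, with $v\in L^2_\gamma\cap L^\infty_\gamma$ for the measure $dX\,dy$. Let $\mathsf M$ be the linear part of $\mathcal N$ on the cylinder, and define $\ell_s$ like $\ell$, with $\langle\cdot\rangle_y$ in place of $\langle\cdot\rangle$. For $\mathbf z=(v,\alpha,\beta)$, set

$$\Psi_s(\mathbf z)=\Big(v+\mathsf M^{-1}\big[\mathcal N(\chi H)+N'(\chi H+v)-N'(\chi H)\big],\ \ \ell_s(\chi H+v-U_0|_s)\Big).$$

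**Proposition 2.4.** For small $\varepsilon>0$, the map $\Psi_s$ has a unique zero $\mathbf z_s=(v_s,\alpha(s),\beta(s))$ near the limiting front. It converges to that front as $\varepsilon\to0$, and $D\Psi_s$ has a uniformly bounded inverse nearby. The zero is analytic in $(s,\varepsilon)$ and real for real $s$. Replacing $s$ by $s+2\pi$ translates it by $(2\pi,2\pi/\sqrt3)$. For real $s$,

$$\operatorname{osc}\beta\le C\operatorname{osc}\alpha. \tag{2.5}$$

*Proof.* Define
$$(\mathsf Ag)_k=M_k^0(\partial_X)^{-1}\langle e^{-ik\cdot z}g\rangle_y\quad(k\in\Gamma_0),\qquad \mathsf BA=\sum_{k\in\Gamma_0}A_ke^{ik\cdot z}.$$
On the lines $\operatorname{Re}\xi=\pm\gamma$, the symbol of $\mathsf M^{-1}-\mathsf{BA}$ tends to zero both uniformly and in $L^2$, summed over the transverse modes. Hence $\mathsf M^{-1}-\mathsf{BA}\to0$ as an operator from $L^2_\gamma$ to $L^2_\gamma\cap L^\infty_\gamma$.

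For $j\ne0$, the operator $M_k^0(\partial_X)^{-1}e^{ij\theta}$ tends to zero in norm on $H^1_\gamma$. Therefore $\mathsf AQ\mathsf B\to(M^0)^{-1}\Pi Q$ on that space.

The maps $\Psi_s$ are holomorphic and uniformly bounded on a fixed ball. By the two limits above, their values at the limiting front tend to zero. Their parameter derivatives are, up to $o(1)$, the images under $\mathsf B$ of those of the amplitude problem. The substitution $v=f+\mathsf BA$ reduces the bordered equation $v+\mathsf{BA}Qv+\dots=f$ to a small perturbation of the one in Lemma 2.2. This gives the uniform inverse, and the contraction principle gives the zero. Analyticity, reality and periodicity follow from local uniqueness.

To prove (2.5), let $\mathcal E=\langle\mathcal L(H)\rangle$. The conserved quantity associated with translation in $\theta$ vanishes on the front, and equals $\mathcal E-q\partial_q\mathcal E$ on $H$. Thus $\varepsilon\mathcal E-q\partial_\beta\mathcal E=0$. At $(\varepsilon,\alpha,\beta)=(0,1,0)$ we have $\partial_\beta^2\mathcal E=4\sum_{\Gamma_0}k_1^4=9$. So $\beta$ is an analytic function of $(\varepsilon,\alpha)$ near $(0,1)$. ∎

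### 2.5 Fronts for complex values of the parameter

For complex $w$, the symbol $M_k$ has zeros at large frequencies. We avoid them by a cutoff, at the price of an exponentially small residual.

Choose $K$ large, depending on $\delta$, and put $n_0=\lfloor2(1-\delta)K\rfloor$ and $\rho=n_0/2+1/4$. A number $\Lambda\in[|w|/2,3|w|]$ is an *admissible cutoff* if one of the following holds:

- **Type I:** $0\le\operatorname{Im}w\le K+5$ and $\Lambda\le(1-\delta)\operatorname{Re}w$.
- **Type II:** $\operatorname{Im}w\ge K$ and $\Lambda\le(1-\delta)\sqrt2\,|w|^2/\operatorname{Im}w$.

We write $f\preceq g$ if $|f|\le e^{C\delta|w|}g$ for all large $|w|$, **with $C$ independent of $\delta$ and $K$**. This notation absorbs powers of $|w|$.

On the line $\operatorname{Im}X=Y$ we use the norm
$$\|W\|_Y=\|e^{-\rho X}W\|_{H^8}+\|e^{X/4}W\|_{H^8},$$
with derivatives in both $X$ and $z$. The unknown is $Z=(W,p)$, where $p=(c,\alpha,\beta)$. We denote the corresponding space by $\mathcal Z_Y$. The space $\mathcal Z$ consists of those $Z$ that are holomorphic on the strip, with norms bounded uniformly in $|Y|\le d$. Each $Z$ represents the function

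$$U=U_{\rm far}+W,\qquad U_{\rm far}=(1-\chi)S_{n_0}+\chi H .$$

Let $h_\pm(i\eta)$ be the convolution of $\pm i\max(\pm\eta-\Lambda,0)$ with a Gaussian density of variance $\Lambda^{1/2}$. Extend $h_\pm$ to entire functions, and put $h(\xi)=\xi-h_+(\xi)-h_-(\xi)$. On the strip $-1/4\le\operatorname{Re}\xi\le\rho$ these functions have two properties:

- $h$ takes values within $o(1)$ of the rectangle $[-1/4,\rho]+i[-\Lambda,\Lambda]$.
- $|h_\pm(\xi)|\le\exp(-\Lambda^{9/8})$ when $\pm\operatorname{Im}\xi\le\Lambda-\Lambda^{7/8}$.

For $k\in\Gamma_0$, let $J_k=(\xi-\lambda)/(\xi-\rho-1)$, where $\lambda$ is the corresponding root $\lambda_i$. Put $J_k=1$ for all other $k$. By (S1) and (S2), $G_k=J_k/M_k$ is holomorphic and uniformly bounded near the rectangle. With $h=h(\partial_X)$, define

$$\Phi(Z)=\Big(J(h)W+G(h)\big[\mathcal N(U_{\rm far})+N'(U)-N'(U_{\rm far})\big],\ \ \ell(U-U_0)\Big).$$

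Let $Z_0$ represent the limiting front.

**Proposition 2.5.** For admissible $(w,\Lambda)$, the map $\Phi$ has a unique zero $Z\in\mathcal Z$ near $Z_0$. It is holomorphic in $w$ for fixed $\Lambda$, and it tends to $Z_0$ as $|w|\to\infty$. Near $Z_0$, the derivative $D\Phi$ has a uniformly bounded inverse on $\mathcal Z$ and on every $\mathcal Z_Y$. Moreover, $\mathcal N(U)=R^++R^-$, where

$$\|R^\pm\|_Y\preceq e^{-\Lambda(d\pm Y)} \tag{2.6}$$

with $H^4$ in place of $H^8$.

*Proof.* The modes of $U_{\rm far}$ outside $\Gamma_0$ are $O(\varepsilon^2)$. So $\mathcal N(U_{\rm far})$ is holomorphic in $(\varepsilon,p)$ at $\varepsilon=0$, with values in the weighted space. The maps $\Phi$ are therefore holomorphic and uniformly bounded on a fixed ball, and they converge pointwise to a limit $\Phi^0$ with $\Phi^0(Z_0)=0$.

The derivative $D\Phi^0(Z_0)$ is invertible. On modes outside $\Gamma_0$ it is the identity. On $\Gamma_0$, we divide by $G^0$ and solve by Lemma 2.2. The forcing decays at rate $\rho$ on the left. So, up to a remainder with that decay, the solution is a derivative of $S_{n_0}$ with respect to $p$. This determines the $c$-component uniquely.

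Put $E=G(h)-G^0$. Its symbol tends to zero locally uniformly in $\xi$, uniformly in $k$. By (S1) and (S2), its supremum is at most $C(\delta K)^{-2}+o(1)$. Indeed, in type II the nonzero points of $iw\mathbb Z$ are at distance at least $\delta K-1$ from the rectangle.

The norm of multiplication by $Q$ does not depend on $K$. We may therefore choose $K$ so that $\|EQ\|\le1/2$. Since $G^0$, $J^0-1$ and $\ell$ are smoothing in $X$, the operators $G^0QE$, $(J^0-1)E$ and $\ell E$ tend to zero in norm. Thus
$$D\Phi(Z_0)=D\Phi^0(Z_0)\circ\operatorname{diag}(I+EQ,\,I)+o(1).$$
The contraction principle gives the zero.

Finally, $\mathcal N(U)=(M(\partial_X)-M(h))W$. This multiplier is $h_++h_-$ times a cubic polynomial in $(k,\xi,h)$. Moving from the line $\mp d$ to the line $Y$ multiplies the frequency $\pm\eta$ by $e^{-\eta(d\pm Y)}$. Together with the bound on $h_\pm$, this gives (2.6). ∎

**Remark 2.6.** For type II, conjugating each Fourier coefficient $U_k(X)$ for real $X$, together with $c$, $\alpha$ and $q$, maps the solution at $w$ to the solution at $-\bar w$. For imaginary $w$, the quantities $c,\alpha,q,\lambda_i$ are therefore real.

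## 3 Rigorous bounds on the pinning functional

In this section we show that the following hypothesis is false. Note that $2\sqrt2\,d>2\pi$ by Lemma 2.1.

**Hypothesis 1.** There is $\kappa\in(2\pi,2\sqrt2\,d)$ such that $\operatorname{osc}_{s\in\mathbb R}\alpha(s)\le e^{-\kappa w}$ for all large real $w$.

### 3.1 The functional near the real axis

Let $\varphi=e^{iwX-i\theta}$. This function equals $e^{-is}$ and satisfies $D\varphi=0$. We want to give a meaning to $\int\langle\varphi\mathcal L(U)\rangle\,dX$, although $\varphi$ grows on the left when $\operatorname{Im}w>0$. Expand

$$\mathcal L(S+V)=\mathcal L(S)+\mathcal N(S)V+\mathcal Q(S,V)+D\mathcal B(S,V)+\partial_y(\cdots), \tag{3.1}$$

where $\mathcal B$ is bilinear and $\mathcal Q$ is at least quadratic in $V$.

Suppose that $U=S_n+V$, where $V$ and $\mathcal N(S_n)$ decay on the left at a rate greater than $\operatorname{Im}w/2$. Suppose also that $U-H$ decays exponentially on the right. We define

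$$\begin{aligned}F(U)={}&\operatorname{f.p.}\!\int_{-\infty}^{X_1}\langle\varphi\mathcal L(S_n)\rangle+\int_{-\infty}^{X_1}\big\langle\varphi\,(\mathcal N(S_n)V+\mathcal Q(S_n,V))\big\rangle\\&+\varepsilon\langle\varphi\mathcal B(S_n,V)\rangle\big|_{X_1}+\operatorname{f.p.}\!\int_{X_1}^{\infty}\langle\varphi\mathcal L(U)\rangle .\end{aligned} \tag{3.2}$$

In a finite part, each explicit exponential $e^{\lambda X}$ is integrated with primitive $e^{\lambda X}/\lambda$, and the value at infinity is discarded. By (3.1), $F(U)$ is independent of $X_1$ and of the permissible choice of $n$. We take $X_1=-2\delta$. For perturbations $V$ that decay at the stated rates, (3.1) also gives

$$F(U+V)-F(U)=\int\big\langle\varphi\,(\mathcal N(U)V+\mathcal Q(U,V))\big\rangle . \tag{3.3}$$

If $0\le\operatorname{Im}w\le K+5$ and $\operatorname{Re}w$ is large, then $2\rho>\operatorname{Im}w$. So $F$ is a holomorphic function of $Z$ on a fixed ball in $\mathcal Z_Y$, where

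$$|F|\le|w|^Ce^{-Y\operatorname{Re}w}. \tag{3.4}$$

For $Z\in\mathcal Z$, its value is independent of $Y$. We write $F_\Lambda(w)$ for its value at the zero of $\Phi$.

The next two lemmas show that a residual of size $e^{-d\operatorname{Re}w}$ affects $F$ only to third order. This gain is the reason a modest lower bound on $d$ suffices.

**Lemma 3.1.** Let $0\le\operatorname{Im}w\le K+5$, and let $(1-3\delta)\operatorname{Re}w\le\Lambda\le\Lambda'$ be admissible cutoffs. Then
$$F_{\Lambda'}(w)-F_\Lambda(w)\preceq e^{-3d\operatorname{Re}w}.$$

*Proof.* We use primes for objects belonging to $\Lambda'$. The first component of $\Phi'(Z)$ is $G(h')(M(h')-M(h))W$. It splits into two parts satisfying (2.6). No derivatives are lost, since $G_k=O(|k|^{-4})$. Applying the inverse of $D\Phi'$ gives

$$Z'-Z=Z^++Z^-+Z^{\rm rem},\qquad \|Z^\pm\|_Y\preceq e^{-\Lambda(d\pm Y)},\qquad \|Z^{\rm rem}\|_0\preceq e^{-2d\Lambda}. \tag{3.5}$$

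This holds for any two admissible cutoffs $\Lambda\le\Lambda'$, without restriction on $\operatorname{Im}w$.

The $p$-components of $Z^\pm$ do not depend on $Y$. Taking $Y=\pm d$ therefore gives $p'-p\preceq e^{-2d\Lambda}$. By (3.4) with $Y=d$, we also have $\partial_pF\preceq e^{-d\operatorname{Re}w}$.

Now expand $F(Z')-F(Z)$ to second order. The term $\partial_pF\cdot(p'-p)$ and the cubic remainder have the required size. By (3.3), the derivative in $W$ is the pairing with $\varphi(R^++R^-)$. So the terms containing $Z^{\rm rem}$ have the required size as well.

What remains is a sum of bilinear terms in $R^\pm$ and $Z^\pm$, each of which may be evaluated on any line. For the signs $(+,+)$ and $(+,-)$ we take $Y=d$. This gives the bounds $e^{-4d\Lambda-d\operatorname{Re}w}$ and $e^{-2d\Lambda-d\operatorname{Re}w}$. For $(-,-)$ we take $Y=-d$, which gives $e^{-4d\Lambda+d\operatorname{Re}w}$. ∎

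**Lemma 3.2.** Under Hypothesis 1, $F_\Lambda(w)\preceq e^{-\kappa w}$ for real $w$ and admissible $\Lambda\ge(1-3\delta)w$.

*Proof.* Define the renormalized energy on the cylinder by
$$\mathsf E_s(\mathbf z)=\int\langle\mathcal L(\chi H+v)-\chi\mathcal L(H)\rangle_y\,dX .$$
We write $[f]_1$ for the coefficient of $e^{is}$ in a $2\pi$-periodic function $f$. If $f$ is holomorphic, then

$$|[f]_1|\le e^{-Yw}\sup_{\operatorname{Im}s=-Yw}|f|. \tag{3.6}$$

Let $\tilde{\mathbf z}_s$ be the restriction to the cylinder of the solution from Proposition 2.5. The Fourier transform of $\chi'$ at frequency $w$ is $O(e^{-w^2/4})$. So, by Fubini's theorem, $[\mathsf E_s(\tilde{\mathbf z}_s)]_1$ equals $F_\Lambda(w)$ up to a negligible error.

By Hypothesis 1, (2.5) and analyticity in $s$, we have $\alpha'(s),\beta'(s)\preceq e^{-\kappa w}$. Differentiate $\mathsf E_s(\mathbf z_s)$ in $s$. The variation of the front at frozen parameters contributes nothing, because the front is an exact solution. The subtracted term contributes $\varepsilon\int\chi'\langle\mathcal L(H)\rangle_y$, whose first harmonic at frozen parameters is again negligible. Hence
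$$[\mathsf E_s(\mathbf z_s)]_1\preceq e^{-\kappa w}.$$

It remains to compare the two energies. The residual $\Psi_s(\tilde{\mathbf z}_s)$ splits into two holomorphic parts of size $\preceq e^{-\Lambda(d\pm Y)}$. For its first component this is (2.6). Its second component is a bounded holomorphic periodic function of $s$ with mean zero, which we split into positive and negative harmonics.

By Proposition 2.4, $\mathbf z_s-\tilde{\mathbf z}_s$ therefore has a decomposition of the form (3.5). Elliptic regularity gives the same bounds in $H^4_\gamma$, at the cost of a power of $w$. We expand $\mathsf E_s$ as in Lemma 3.1, using (3.6) in place of (3.4). All terms contribute $\preceq e^{-3dw}$, except possibly the one linear in the difference of the parameters.

That difference has mean $\preceq e^{-2d\Lambda}$, as one sees by taking $Y=\pm d$ in its two parts. Its oscillation is $\preceq e^{-\kappa w}$. It multiplies $\partial_{(\alpha,\beta)}\mathsf E_s(\tilde{\mathbf z}_s)$, which is $\preceq1$ and has first harmonic $\preceq e^{-dw}$. So this term contributes $\preceq e^{-\kappa w}$. ∎

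### 3.2 The functional away from the real axis

When $\operatorname{Im}w$ is large, (3.2) requires a number of tail terms proportional to $\operatorname{Im}w$. A *frame* at $w$ is a pair $(\Lambda,n)$, where $\Lambda$ is a cutoff of type II and
$$\tfrac32\operatorname{Im}w\le n\le2(1-\delta)\operatorname{Im}w .$$
Given a frame, put
$$r=(1-\delta)n/2,\qquad X_0=-d\Lambda/r,\qquad V=U-S_n .$$

**Lemma 3.3.** If $K$ is large enough, then for real $X\le-2\delta$ and $0\le j\le4$,
$$\|\partial_X^jV(X)\|_{H^4(\mathbb T)}\preceq e^{rX}+e^{-d\Lambda}.$$

*Proof.* On $\Omega=\{\operatorname{Re}X<-\delta,\ |\operatorname{Im}X|<d\}$ we have
$$M(\partial_X)V+\tilde QV=R^++R^--\mathcal N(S_n).$$
Here $\tilde Q$ is a polynomial in $U$ and $S_n$. It is bounded in $H^4(\mathbb T)$ by a constant depending on $\delta$ but not on $K$. Introduce the weights
$$\omega_0=e^{r(\operatorname{Re}X+\delta)},\qquad \omega_\pm=e^{K\operatorname{Re}X/2-\Lambda(d\pm\operatorname{Im}X)},$$
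and the norms $\|f\|_\omega=\|f/\omega\|_{L^2(\mathbb C;H^4(\mathbb T))}$.

We extend $M$ to an operator $M^\sharp$ on functions that need not be holomorphic. On modes with $|k_2|<1$, we read $\partial_X$ as the horizontal derivative. By (S1), the symbol has modulus at least $C^{-1}(\delta K)^2$ for $K/2\le\operatorname{Re}\xi\le r$.

On modes with $|k_2|>1$, we read $\varepsilon\partial_X$ as the real derivative along the vector $\varepsilon\in\mathbb C$. Along this vector, the logarithmic derivatives of the three weights have modulus at most $(1-\delta/2)\sqrt2$, because $\Lambda$ is of type II. So (S2) applies.

In both cases no zero of the symbol separates the weights. A single convolution operator therefore inverts $M^\sharp$ in all three norms, with bound $C(\delta K)^{-2}$. The same bound holds on the sum of the three spaces. The norm of that sum is equivalent, with absolute constants, to $\|\cdot\|_\omega$ for $\omega=\omega_0+\omega_++\omega_-$.

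Apply this to $V$, cut off within distance $1/|w|$ of $\partial\Omega$. By Proposition 2.5 and (2.4), $e^{-KX/2}V$ has polynomially bounded $H^8$ norm on each horizontal half-line of $\Omega$. Near $\partial\Omega$ we have $\omega\ge C^{-1}e^{K\operatorname{Re}X/2}$. So the commutator with the cutoff has norm $\preceq1$. The right-hand side has norm $\preceq1$ by (2.4) and (2.6). For large $K$ we absorb $\tilde QV$, and conclude that the cut-off function has norm $\preceq1$. Cauchy estimates on discs of radius $1/|w|$ give the lemma. ∎

Let $\zeta$ be smooth, equal to $0$ on $(-\infty,-\delta]$ and to $1$ on $[0,\infty)$. Define
$$F_{\Lambda,n}(w)=F\big(S_n+\zeta(X-X_0)V\big).$$
Write
$$\langle e^{-i\theta}\mathcal L(S_n)\rangle=\sum_{\mathbf m}L_{\mathbf m}e^{\lambda_{\mathbf m}X}.$$
The sum runs over multi-indices of $\theta$-frequency $1$ and order at most $4n$. Lemma 2.3 gives, for each fixed $\tau\ge0$,

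$$L_{\mathbf m}\preceq(\cosh\tau)^{|\mathbf m|}e^{-\tau|m_1-m_2|}. \tag{3.7}$$

**Lemma 3.4.** The functions $F_{\Lambda,n}$ have the following properties.

(a) For a fixed frame,
$$F_{\Lambda,n}(w)=\sum_{\mathbf m}\frac{L_{\mathbf m}e^{-2\delta(\lambda_{\mathbf m}+iw)}}{\lambda_{\mathbf m}+iw}+F^{\rm reg}(w),$$
where $F^{\rm reg}$ is holomorphic and $F^{\rm reg}\preceq1$.

(b) Suppose $|\operatorname{Re}w|\ge\delta|w|/2$. Then $F_{\Lambda,n}\preceq1$. If $(\Lambda',n')$ is another frame with $\Lambda'\ge\Lambda$ and $n'\ge n$, then
$$F_{\Lambda',n'}-F_{\Lambda,n}\preceq\mathfrak e,\qquad \mathfrak e=e^{(2r-\operatorname{Im}w)X_0}=e^{-d\Lambda(2-\operatorname{Im}w/r)}.$$

(c) If $\operatorname{Im}w\le K+5$ and $n\le n_0$, then $F_{\Lambda,n}-F_\Lambda\preceq\mathfrak e$.

*Proof.* Since $e^{rX_0}=e^{-d\Lambda}$, Lemma 3.3 gives $\zeta(X-X_0)V\preceq e^{rX}$. As $2r>\operatorname{Im}w$, the last three terms of (3.2) are $\preceq1$. This proves (a). In the region considered in (b), the denominators have modulus at least $1$, because $\operatorname{Im}\lambda_{\mathbf m}=o(|w|)$. This proves the first claim in (b).

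For the second claim, we first keep the solution with cutoff $\Lambda'$ and change its gluing data from $(n',X_0')$ to $(n,X_0)$. The glued function changes only for $X\le\max(X_0,X_0')$. There, both the change and the residual are
$$\preceq e^{rX}\mathbf 1_{X\le X_0}+e^{r'X}+e^{-d\Lambda'}\mathbf 1_{X\ge\min(X_0,X_0')-\delta}.$$
We integrate the square of this bound against $e^{-X\operatorname{Im}w}$. By (3.3), $F$ changes by $\preceq\mathfrak e+\mathfrak e'\le2\mathfrak e$.

Next we keep $(n,X_0)$ and change the solution. By (3.5), $\|Z'-Z\|_0\preceq e^{-d\Lambda}$. Cauchy estimates in $p$ show that the first, third and fourth terms of (3.2) change by $\preceq e^{-d\Lambda}\le\mathfrak e$. The second changes by
$$\preceq e^{-d\Lambda}\int_{X_0-\delta}^{0}e^{(r-\operatorname{Im}w)X}dX\preceq\mathfrak e .$$

In case (c), $V$ decays at rate $r$ with a polynomially bounded norm, by Proposition 2.5 and (2.4). So (c) follows directly from (3.3). ∎

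### 3.3 The Phragmén–Lindelöf estimate

For $w$ in the first quadrant, define the *standard frame* by
$$\Lambda=(1-2\delta)\sqrt2\,\max(2\operatorname{Re}w,|w|),\qquad n=\lfloor2(1-2\delta)\operatorname{Im}w\rfloor .$$
This cutoff is of type II because $2\operatorname{Re}w\operatorname{Im}w\le|w|^2$. For this frame, $\mathfrak e\preceq e^{-2\sqrt2d\operatorname{Re}w}$.

**Proposition 3.5.** Under Hypothesis 1, the standard frame satisfies $F_{\Lambda,n}(w)\preceq e^{-\kappa\operatorname{Re}w}$ whenever $\operatorname{Re}w\ge\delta|w|$ and $\operatorname{Im}w\ge K+5$.

*Proof.* Cover the far part of the sector $\{\operatorname{Im}w\ge0,\ \operatorname{Re}w\ge\delta|w|\}$ by discs of radius $2$, centred at integer points $w_0$. If $\operatorname{Im}w_0\le K+3$, use on that disc the function $F_\Lambda$ with $\Lambda=(1-2\delta)\operatorname{Re}w_0$. Otherwise use $F_{\Lambda,n}$ with the standard frame at $w_0$. This is a frame throughout the disc, since $\delta K$ is large.

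These local functions are holomorphic and $\preceq1$. By Lemmas 3.1 and 3.4, any two differ on an overlap by $\preceq e^{-\kappa\operatorname{Re}w}$. Here two frames are compared through their componentwise minimum.

Patch the local functions with a partition of unity, and multiply the result by $\exp(\kappa w-C'\delta(1-i)w)$. For $C'$ large and independent of $\delta$, we obtain a smooth function $f$ of at most exponential growth with $|\bar\partial f|\le e^{-\delta|w|}$. It is bounded on the real axis by Lemma 3.2. It is bounded on the other boundary ray because $\operatorname{Re}w=\delta|w|$ there.

The Cauchy transform of $\bar\partial f$ is bounded and continuous. Subtracting it leaves a holomorphic function of exponential type, bounded on the boundary of a truncated sector of opening less than $\pi/2$. By the Phragmén–Lindelöf principle, $f$ is bounded. Lemma 3.4(b) transfers this bound to the standard frame at $w$. ∎

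### 3.4 Residues on the imaginary axis

**Proposition 3.6.** Hypothesis 1 is false.

*Proof.* Assume that it holds. Let $v$ be large and $\eta=1/100$. On the square $|\operatorname{Re}w|,|\operatorname{Im}w-v|\le\eta v$ we use the single frame $\Lambda=1.3v$, $n=\lfloor1.9v\rfloor$, and write $F=F_{\Lambda,n}$.

On the square, $\lambda_{\mathbf m}=|\mathbf m|/2+o(v)$. Cauchy estimates on a slightly larger square give $\partial_w\lambda_{\mathbf m}=o(1)$. So $\lambda_{\mathbf m}+iw$ has at most one zero $w_{\mathbf m}$ there. By Remark 2.6, this zero is imaginary, and the derivative at the zero is $i$ times a real number $1+o(1)$.

*Step 1: an upper bound for a sum of residues.* There are $O(v^3)$ poles. We move the horizontal sides of the square inwards by at most $1$, so that they stay at distance $v^{-4}$ from all poles.

On the resulting contour, $F\preceq e^{-\kappa|\operatorname{Re}w|}$. For $|\operatorname{Re}w|\le\delta|w|$ this is Lemma 3.4(a). Elsewhere it follows from Proposition 3.5, Remark 2.6 and Lemma 3.4(b), since our frame has $\mathfrak e\le e^{-v}$.

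Put $\varsigma=(\kappa-2\pi)/2$ and
$$T(w)=\exp\Big(\frac{2\pi w}{\sqrt{\alpha(w)}}+\frac{\varsigma(w-iv)^2}{\eta v}\Big).$$
On the contour,
$$FT\preceq\exp\Big(-\varsigma|\operatorname{Re}w|-\frac{\varsigma(\operatorname{Im}w-v)^2}{\eta v}\Big)\preceq e^{-\varsigma\eta v}.$$
The residue theorem gives

$$\sum_{\mathbf m}g_{\mathbf m}\,L_{\mathbf m}\,e^{2\pi w_{\mathbf m}/\sqrt\alpha}\preceq e^{-\varsigma\eta v}, \tag{3.8}$$

where each term is evaluated at $w_{\mathbf m}$. The weights $g_{\mathbf m}$ lie in $(0,2]$. Moreover, $g_{\mathbf m}=e^{-o(v)}$ when $|\mathbf m|=2v$.

*Step 2: the sign of the residues.* At $w=w_{\mathbf m}$ the parameters $c_i$ are positive, and $M_k(\lambda_{\mathbf n})-\alpha$ is $-|w|^2$ times the square of a real number. The divisors $-M_k(\lambda_{\mathbf n})$ in (2.2) are therefore positive. For bounded $|\mathbf n|$ this follows from the limit $\varepsilon\to0$, and for large $|\mathbf n|\le n$ it follows from (S1) and (S2). So all the $s_{\mathbf n}$ have nonnegative Fourier coefficients.

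Split $S_n=S_<+S_=+S_>$ according to whether the order is less than, equal to, or greater than $|\mathbf m|/2$. Note that $n\ge|\mathbf m|/2$. Since $\lambda_{\mathbf m}+iw=0$, terms of the form $D\mathcal B$ do not contribute to $L_{\mathbf m}$. By (3.1), neither does $S_>$. A second use of (3.1), together with (2.2), shows that $L_{\mathbf m}$ is the $\mathbf m$-coefficient of
$$\big\langle e^{-i\theta}\big(N(S_<)-\tfrac12S_=MS_=\big)\big\rangle .$$

Now $N(-S)=S^3/2+S^4/30$ has positive coefficients, and $m_3+m_4$ is even. Hence

$$(-1)^{|\mathbf m|}L_{\mathbf m}\ge\frac{c^{\mathbf m}}{30}\sum\big\langle e^{-i\theta}s_{\mathbf n^1}s_{\mathbf n^2}s_{\mathbf n^3}s_{\mathbf n^4}\big\rangle\ge0. \tag{3.9}$$

The sum is over $\mathbf n^1+\dots+\mathbf n^4=\mathbf m$, with all four orders less than $|\mathbf m|/2$.

*Step 3: the phases.* At $w_{\mathbf m}$ put $e_*=\sqrt\alpha/|w|$. The four modes then have the real $x$-frequencies
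$$\sqrt{1-e_*},\quad-\sqrt{1+e_*},\quad\sqrt{\tfrac14-e_*},\quad-\sqrt{\tfrac14+e_*}.$$
The equation $\lambda_{\mathbf m}+iw=0$ says that their sum with weights $m_i$ is zero. We expand in $e_*$ and use $m_1-m_2+(m_3-m_4)/2=1$. The result is
$$\frac1{e_*}=\frac{|\mathbf m|}2+O\Big(\frac{1+|m_1-m_2|}{v}\Big).$$

The exponential in (3.8) is $e^{2\pi i/e_*}$. So there is an absolute constant $\tau>0$ such that every term with $|m_1-m_2|\le\tau|\mathbf m|$ has real part at least $\frac12g_{\mathbf m}|L_{\mathbf m}|$. By (3.7) and $\cosh\tau\le e^{\tau^2/2}$, the other terms sum to $\preceq e^{-\tau^2v/2}$. Therefore

$$L_{\mathbf m}\preceq e^{-\varsigma\eta v}+e^{-\tau^2v/2}\qquad\text{if }|\mathbf m|=2v\text{ and }|m_1-m_2|\le\tau|\mathbf m|. \tag{3.10}$$

*Step 4: one large residue.* At $\varepsilon=0$, the $b$-component of the positive series has radius $1$, and there are polynomially many multi-indices of each order. So there is a multi-index $\mathbf n_0$, of $\theta$-frequency $1/2$ and arbitrarily large order $N_0$, for which the coefficient of the mode $(1/2,\sqrt3/2)$ in $s_{\mathbf n_0}c_0^{\mathbf n_0}$ is at least $e^{-\delta N_0}$.

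Write $\bar{\mathbf n}=(n_2,n_1,n_4,n_3)$, and define $\mathbf n_{j+1}=2\mathbf n_j+\bar{\mathbf n}_j$. For large $l$, take
$$\mathbf m=3\mathbf n_l+\bar{\mathbf n}_l,\qquad v=|\mathbf m|/2=2\cdot3^lN_0 .$$
This $\mathbf m$ has $\theta$-frequency $1$, and $m_1-m_2$ is independent of $l$. So (3.10) applies.

At $w_{\mathbf m}$, let $t_j$ be the smaller of the coefficients of the modes $(\pm1/2,\sqrt3/2)$ in $s_{\mathbf n_j}c^{\mathbf n_j}$ and $s_{\bar{\mathbf n}_j}c^{\bar{\mathbf n}_j}$, respectively. By symmetry at $\varepsilon=0$ and continuity, $t_0\ge e^{-2\delta N_0}$ for large $l$. The divisors on these modes are at most $C|\mathbf n|^2$. So (2.2) and positivity give
$$t_{j+1}\ge\frac{t_j^3}{C(3^jN_0)^2},\qquad\text{hence}\qquad\log t_l\ge-3^l(2\delta N_0+C\log N_0).$$

Fix $N_0$ so large that $C\log N_0\le\delta N_0$. By (3.9),
$$|L_{\mathbf m}|\ge t_l^4/30\ge e^{-6\delta v}/30 .$$
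The constants $\varsigma,\eta,\tau$, and the constant implicit in $\preceq$, do not depend on $\delta$. For sufficiently small $\delta$, this contradicts (3.10) as $l\to\infty$. ∎

## 4 Application to pinning and snaking

### 4.1 Pinning of the fronts

Part 1 of Theorem 1.2 is Proposition 2.4, with $\mu(s)=\varepsilon^2\alpha(s)$.

The function $\alpha$ is bounded, periodic and holomorphic for $|\operatorname{Im}s|\le dw$. So $\operatorname{osc}\alpha\le Ce^{-dw}$, which gives the upper bound in (1.2). If the lower bound failed, Hypothesis 1 would hold, contrary to Proposition 3.6.

The Fourier coefficients of $\alpha(s)$ are analytic functions of $\nu\in(0,\nu_0)$. By (1.2), some coefficient other than the mean is not identically zero. Its zeros are isolated, and they include every $\nu$ with $\mu_-=\mu_+$. This proves part 2.

### 4.2 Snaking of the hexagon strips

The following gluing argument is the analogue on the cylinder of the forcing theorems in [3, 4].

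Fix $\nu$ and $\theta_0\in\{0,\pi\}$, and define
$$(\mathcal RU)(\theta,y)=U\big(2\theta_0-\theta,\ y+2\theta_0/\sqrt3\big).$$
This involution preserves both the equation and $H$.

Let $L_H$ be the linearization at $H$, on spaces with the weight $1/\cosh(\varepsilon(\theta-\theta_0)/5)$. The reduction in the proof of Proposition 2.4 compares it with the constant-coefficient amplitude operator at $(1,1)$. The only exponent of that operator with $|\operatorname{Re}\xi|\le1/5$ is a double zero. So, after decreasing $\nu_0$, the operator $L_H$ is onto and has a two-dimensional kernel.

This kernel is spanned by $H_\theta$, which is odd under $\mathcal R$, and by $(\theta-\theta_0)H_\theta+q\partial_qH$, which is even. Choose a compactly supported functional $\ell_*$ that is nonzero on the even function. Then $(L_H,\ell_*)$ is an isomorphism on $\mathcal R$-symmetric functions.

For $s\ll0$, let $\omega$ be the symmetric weight equal to $\cosh(X/5)$ for $\theta\le\theta_0$. We seek
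$$U=\chi\cdot(\mathcal R\chi)\cdot H(\alpha,\beta)+v_s+\mathcal Rv_s+v,$$
where $v$ is symmetric and lies in $H^4$ with weight $\omega$. We impose three conditions: the equation $\mathcal N(U)=0$, the phase condition of $\Psi_s$ on the left half of the cylinder, and $\omega(\theta_0)\ell_*(v)=0$.

Since $v_s$ decays at rate $1/4$ in $X$, the residual at $(v,\alpha,\beta)=(0,\alpha(s),\beta(s))$ is $O(e^{-\varepsilon|s|/20})$.

The derivative there has an inverse bounded uniformly as $s\to-\infty$. To construct it, split the data by a partition of unity with derivatives $O(1/|s|)$, whose transitions lie midway between the fronts and $\theta_0$. Near the fronts, solve by Proposition 2.4 with $\gamma=1/5$. Near $\theta_0$, solve with $(L_H,\ell_*)$. Multiply these solutions by slightly wider cutoffs and add them. The commutators are $O(1/|s|)$, and all other errors are exponentially small. A Neumann series gives a right inverse, and the same cutoffs applied to a kernel element give injectivity.

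Since $\omega\ge1$, the nonlinear terms are also bounded uniformly. The contraction principle now gives a strip for each $s<s_0$, depending analytically on $s$, with parameter
$$\mu(s)+O(e^{-\varepsilon|s|/20}).$$

If $\mu_-<\mu_+$, this function has infinitely many local maxima and minima. It takes every value in $(\mu_-,\mu_+)$ along a sequence $s\to-\infty$, and the corresponding strips have widths tending to infinity. This proves part 3 and completes the proof of Theorem 1.2. ∎

## Appendix A: The strip of analyticity

We prove the last assertion of Lemma 2.1. Notation in this appendix is local. Put
$$\sigma=\tfrac13(2a+b),\qquad g=\tfrac13(b-a),\qquad f(\sigma)=\sigma(\sigma-\tfrac12)(\sigma-1),\qquad j(\sigma)=\sigma(1-\sigma)/\sqrt2 .$$
System (2.1) and its first integral become

$$\sigma''=f+f'g+4.2\sigma g^2+2.6g^3, \tag{A.1}$$

$$g''=\tfrac12f+kg,\qquad k=0.75+2.1\sigma^2+(3+3.9\sigma)g+4.3g^2, \tag{A.2}$$

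$$\sigma'^2+2g'^2=j^2+2fg+g^2\big(1.5+4.2\sigma^2+(4+5.2\sigma)g+4.3g^2\big). \tag{A.3}$$

**Bounds on the real line.** We have $0<\sigma<1$, $\sigma'>0$ and $|f|/2\le0.0241$. If $g\ge0$, then $k\ge0.75$. If $g<0$, then $b\ge0$ gives $\sigma\ge2|g|$, and so $k\ge0.75-3|g|+4.9g^2$.

The function $t(0.75-3t+4.9t^2)$ is increasing and exceeds $0.025$ at $t=0.04$. Evaluating (A.2) at a maximum of $|g|$ therefore gives $|g|\le0.04$. Hence $k\ge0.63$, and $|g|''\ge0.63(|g|-0.039)$ wherever $g\ne0$. Integrating this inequality in the direction of increasing $|g|$, up to the next critical point, yields

$$|g|+|g'|/\sqrt{0.63}\le0.039. \tag{A.4}$$

Next let $\psi=\sigma'-j(\sigma)$, which tends to zero at both ends. If $|\sigma-\frac12|\le0.2$, then $j\ge0.148$, and (A.3) gives $-0.0053\le\sigma'^2-j^2\le0.0093$. So $|\psi|\le0.036$ there.

At a critical point of $\psi$ with $|\sigma-\frac12|\ge0.2$, equation (A.1) gives
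$$\sqrt2\,|\sigma-\tfrac12|\,|\psi|\le0.039|f'|+0.0066 .$$
In that range $|f'|\le|\sigma-\frac12|$. Thus, on the whole line,

$$|\psi|\le0.051. \tag{A.5}$$

**A reference solution.** Fix a real $X_0$, and write $\sigma_0=\sigma(X_0)$ and $T_0=2\sigma_0-1$. On the segment $X_0+iY$, $0\le Y\le\pi/\sqrt2$, the solution of $\bar\sigma'=j(\bar\sigma)$ through $\sigma_0$ is
$$\bar\sigma=\frac{1+T}2,\qquad T=\frac{T_0+i\tau}{1+iT_0\tau},\qquad\tau=\tan\frac Y{2\sqrt2}\le1 .$$
It satisfies $\bar\sigma''=f(\bar\sigma)$ and $|T|\le1$. With $t=T_0^2$, we have

$$|f(\bar\sigma)|\le\tfrac18\sqrt{t+\tau^2}\,(1-t)(1+\tau^2)\le\frac{(1+\tau^2)^{5/2}}{12\sqrt3},$$

$$|f'(\bar\sigma)|\le\tfrac14\Big[\big(t(3+\tau^2)-1-3\tau^2\big)^2+16t\tau^2\Big]^{1/2}\le\frac{1+\tau^2}2,$$

$$2.1\,|\bar\sigma^2-\sigma_0^2|=8.4\,\tau\sigma_0^2(1-\sigma_0)\frac{\sqrt{1+\tau^2\sigma_0^2}}{1+t\tau^2}\le1.44\,\tau .$$

The second line uses convexity of the bracket in $t\in[0,1]$. The third uses $\sigma_0^2(1-\sigma_0)\le4/27$ and $\sigma_0^2\le t+1/3$.

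**A majorant on the vertical segment.** Put $v=\sigma-\bar\sigma$ and $\omega^2=0.75+2.1\sigma_0^2$. Define
$$x=(4Y/9)^2,\qquad p=\frac x{1-x},\qquad m=0.04+\frac p4 .$$
Then $\tau^2\le1.026x$, $x=p-xp$, and
$$m_{YY}=\tfrac8{81}(1+6p+9p^2+4p^3).$$

As long as $|v|,|g|\le m$, equations (A.1) and (A.2) give
$$|g_{YY}+\omega^2g|\le\tfrac12|f(\bar\sigma)|+\Big(\frac{1+\tau^2}4+1.44\tau\Big)m+11.85m^2+10.8m^3,$$
$$|v_{YY}|\le(1+\tau^2)m+8.7m^2+10.8m^3 .$$

We have $\frac12|f(\bar\sigma)|\le0.0241+0.116x$. Since $\tau\le\frac14+\tau^2$, the coefficient of $m$ in the first inequality is at most $0.61+1.74x$. Expanding in $p$, and using $xp\le p^2$, we obtain
$$|g_{YY}+\omega^2g|\le0.069+0.589p+1.072p^2+0.169p^3<m_{YY},$$
$$|v_{YY}|+0.034\le0.089+0.479p+0.842p^2+0.169p^3<m_{YY}.$$
The second comparison holds coefficient by coefficient. The first uses $0.184p^2\le0.02+0.226p^3$ for $p\ge0$.

By (A.4), the solution of $g_{YY}+\omega^2g=0$ with the given initial data has modulus at most $0.039$. By (A.5), the initial data of $v$ contribute at most $0.051Y\le0.039+0.017Y^2$. Variation of constants therefore gives
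$$|v|,\ |g|\le0.039+\int_0^Y(Y-Y')\,m_{YY}(Y')\,dY'<m(Y).$$

By continuity, this bound holds on the entire segment, uniformly in $X_0$. Negative $Y$ is covered by conjugation. The solution and its derivative are thus uniformly bounded on $|\operatorname{Im}X|\le\pi/\sqrt2$, and local existence extends the solution to a strictly wider strip. ∎

## References

[1] D. J. B. Lloyd, B. Sandstede, D. Avitabile and A. R. Champneys. Localized hexagon patterns of the planar Swift–Hohenberg equation. *SIAM J. Appl. Dyn. Syst.* 7 (2008), 1049–1100.

[2] Y. Pomeau. Front motion, metastability and subcritical bifurcations in hydrodynamics. *Physica D* 23 (1986), 3–11.

[3] M. Beck, J. Knobloch, D. J. B. Lloyd, B. Sandstede and T. Wagenknecht. Snakes, ladders, and isolas of localized patterns. *SIAM J. Math. Anal.* 41 (2009), 936–972.

[4] B. Sandstede. Branches of localized patterned states. arXiv:2507.12277, 2025.

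[5] J. B. van den Berg, G. W. Duchesne and J.-P. Lessard. From heteroclinic loops to homoclinic snaking in reversible systems: rigorous forcing through computer-assisted proofs. arXiv:2507.16798, 2025.

[6] G. Kozyreff and S. J. Chapman. Analytical results for front pinning between an hexagonal pattern and a uniform state in pattern-formation systems. *Phys. Rev. Lett.* 111 (2013), 054501.

[7] A. Doelman, B. Sandstede, A. Scheel and G. Schneider. Propagation of hexagonal patterns near onset. *European J. Appl. Math.* 14 (2003), 85–110.

[8] B. Hilder and J. Jansen. Slow-moving pattern interfaces in general directions for a two-dimensional Swift–Hohenberg-type equation. arXiv:2604.09530, 2026.

[9] J. B. van den Berg, A. Deschênes, J.-P. Lessard and J. D. Mireles James. Stationary coexistence of hexagons and rolls via rigorous computations. *SIAM J. Appl. Dyn. Syst.* 14 (2015), 942–979.

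[10] K. Xie, J. Wu and X. Xie. Growth and coexistence of localized hexagonal patches in the planar Swift–Hohenberg equation. arXiv:2612.04282, 2026.

[11] J. J. Bramburger, D. J. Hill and D. J. B. Lloyd. Localized patterns. arXiv:2404.14987, 2024.

[12] J. P. Gaivão and V. Gelfreich. Splitting of separatrices for the Hamiltonian-Hopf bifurcation with the Swift–Hohenberg equation as an example. *Nonlinearity* 24 (2011), 677–698.

[13] I. Baldomá, M. J. Capiński, M. Guardia and T. M. Seara. Breakdown of heteroclinic connections in the analytic Hopf-zero singularity: rigorous computation of the Stokes constant. arXiv:2206.13840, 2022.

[14] X. Cabré, E. Fontich and R. de la Llave. The parameterization method for invariant manifolds I. *Indiana Univ. Math. J.* 52 (2003), 283–328.

[15] D. J. B. Lloyd and A. Scheel. Continuation and bifurcation of grain boundaries in the Swift–Hohenberg equation. *SIAM J. Appl. Dyn. Syst.* 16 (2017), 252–293.

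[16] V. Gelfreich and D. Sauzin. Borel summation and splitting of separatrices for the Hénon map. *Ann. Inst. Fourier* 51 (2001), 513–567.
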